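# Bounds for arbitrary polynomial progressions in the integers and in the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_1,\dots,P_k$ be any distinct integer polynomials with zero constant term. We prove that every subset of $\{1,\dots,N\}$ of density at least $C(\log\log N)^{-c}$ contains a nontrivial progression $x+P_1(y),\dots,x+P_k(y)$. This solves Gowers's problem of finding reasonable bounds in the polynomial Szemerédi theorem in $\mathbb Z$. We also prove a density bound in the Tao–Ziegler theorem on polynomial progressions in the primes.

## 1. Introduction

Fix $k\ge2$ distinct polynomials $P_1,\dots,P_k\in\mathbb Z[y]$ of degree at most $d$ with zero constant term. One of them may be zero. A *progression* is a tuple of distinct integers $x+P_1(y),\dots,x+P_k(y)$ with $y\ge1$. Unless stated otherwise, the constants $C,c>0$ and all implied constants depend only on the $P_i$, and may change from line to line. We write $[N]=\{1,\dots,N\}$, and $\log_j$ for the $j$-fold logarithm.

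Bergelson and Leibman [BL] proved by ergodic theory that a subset of $[N]$ with no progression has size $o(N)$. Their proof gives no rate. Gowers [G1, Problem 11.4] asked for a quantitative version; see also [P2, Problem 3.3].

**Theorem 1.** *If $N\ge3$ and $A\subseteq[N]$ has $|A|\ge CN(\log\log N)^{-c}$, then $A$ contains a progression.*

In particular, for $r\ge 2$, every $r$-colouring of $[N]$ has a monochromatic progression once $N\ge\exp\exp(r^C)$. The previous general bound for this was Shelah's primitive recursive one [Sh].

**Theorem 2.** *For large $N$, every set of at least $\exp(-c\sqrt{\log_6N})\,\pi(N)$ primes up to $N$ contains a progression.*

### Previous results

For $k\ge3$, density bounds in the integers were known only for special families (see the summaries in [BGS, KMTT]).

| Family | Density bound | Source |
|---|---|---|
| Linear | $\exp(-(\log\log N)^c)$ | Leng–Sah–Sawhney [LSS2] |
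| Linear | $\exp(-(\log N)^c)$ | Kelley–Meka [KM] for $k=3$; announced for all $k$ in [O] |
| Distinct degrees | $(\log N)^{-c}$ | Shao–Wang [SW], after [PP, P1] |
| $a_iy^d$ | $(\log\log N)^{-c}$ | Prendiville [Pr] |
| $a_iP(y)$ | $(\log_3N)^{-c}$, better if $P'(0)\neq0$ | Altman–Sawhney [AS] |
| $0,y,2y,y^3$ | $\exp(-(\log_3N)^c)$ | Bychawski–Głowacki–Spyrydonov [BGS] |

No bound was known even for $x,x+y,x+2y,x+y^2$, which [BGS] describes as out of reach. Theorem 1 covers every family and improves the triple-logarithmic bounds above. It does not improve the first four rows.

In the primes, Henriot [H] obtained relative density $(\log\log N)^{-c}$ for translation-invariant linear systems of complexity one, extending [HR]. Teräväinen and Wang [TW] obtained $\exp(-(\log_3N)^c)$ for all arithmetic progressions. The result announced in [O] would supersede both. For general polynomial progressions, only the qualitative theorem of Tao and Ziegler [TZ1] was known, to our knowledge.

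### The idea

Restricting to an arithmetic progression of step $q$ replaces $P_i(y)$ by $P_i(qy)/q$. Higher-order Fourier analysis produces steps $q$ far larger than the length of the progression, so the usual density increment cannot be iterated.

We instead find increments on sets $\{x+n_1q+n_2q^2+\dots+n_Dq^D\}$, which we model by boxes in $T\mathbb Z[T]$. The substitution $T\mapsto qT^B$ is a ring endomorphism, so it preserves the pattern however large $q$ is. Each increment multiplies the density by a constant and divides $D$ by a constant. Starting from density $\delta$, it therefore suffices to take $D=\delta^{-O(1)}$.

The one deep external input is the inverse theorem of Leng, Sah and Sawhney (Theorem 5.1). We use neither [BL] nor [O].

## 2. Box norms and differencing

Functions on finite sets are real-valued, and $\langle f,g\rangle=\mathbb E fg$. Measures are finitely supported probability measures on abelian groups.

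Call $v$ a *$\tau$-period* of $\mu$, or of a random variable with law $\mu$, if $\sum_x|\mu(x+v)-\mu(x)|\le\tau$. Homomorphisms carry $\tau$-periods to $\tau$-periods. Let $\tilde\mu$ be the law of $a-a'$ for independent $a,a'\sim\mu$. A $\tau$-period of $\mu$ is also one of $\tilde\mu$.

For a function $F$ of independent variables $a_1,\dots,a_s$, the box seminorm is defined by $\|F\|_\square^{2^s}=\mathbb E\prod_{\omega\in\{0,1\}^s}F(a_1^{\omega_1},\dots,a_s^{\omega_s})$, where $a_j^0,a_j^1$ are independent copies of $a_j$. It satisfies the triangle inequality, and
$$|\mathbb E\,F\,b_1\cdots b_s|\le\|F\|_\square\quad\text{if }|b_j|\le1\text{ and }b_j\text{ does not depend on }a_j\tag{2.1}$$
(see [GT2, Appendix B]).

For $f$ on a finite abelian group $G$, put $\Delta_af(x)=\prod_\omega f(x+\omega\cdot a)$ and
$$[f]_{\mu_1,\dots,\mu_s}=\mathbb E_x\,\mathbb E_{a_j\sim\tilde\mu_j}\Delta_af(x)=\mathbb E_x\|f(x+a_1+\dots+a_s)\|_\square^{2^s},$$
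where $a_j\sim\mu_j$ in the last expression. In subscripts, $\mu^j$ means $j$ copies of $\mu$. For lists of measures $\boldsymbol\mu,\boldsymbol\mu'$ we have
$$[f]_{\boldsymbol\mu,\boldsymbol\mu'}=\mathbb E_{a\sim\tilde{\boldsymbol\mu}'}[\Delta_af]_{\boldsymbol\mu},\qquad [f]_\mu=\|\mu*f\|_2^2.\tag{2.2}$$
By Cauchy–Schwarz it follows that
$$[f]_{\boldsymbol\mu}^2\le[f]_{\boldsymbol\mu,\mu}.\tag{2.3}$$
If $|f|\le1$ and $\mu'$ is supported on $\tau$-periods of $\mu$, then $\|\mu*f\|_2\le\|\mu*\mu'*f\|_2+\tau\le\|\mu'*f\|_2+\tau$. So (2.2) gives
$$[f]_{\boldsymbol\mu,\mu}\le[f]_{\boldsymbol\mu,\mu'}+O(\tau).\tag{2.4}$$

Let $\mathcal I$ be an ideal in a commutative ring, $G$ a finite quotient of its additive group, and $y$ a random element of $\mathcal I$. Put
$$\Lambda(f_1,\dots,f_k)=\mathbb E_{x\in G}\,\mathbb E_y\prod_{i=1}^kf_i(x+P_i(y)),\qquad\Lambda(f)=\Lambda(f,\dots,f).$$
The next lemma is a form of Bergelson's PET induction; compare [BL, TZ1].

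**Lemma 2.1.** *For each $i$ there are $r\ge0$, $s\ge1$ and nonzero $R_1,\dots,R_s\in\mathbb Z[h_1,\dots,h_r]$, depending only on $i$ and the $P_j$, with the following property. If $\lambda,\mu$ are measures on $\mathcal I$ supported on $\tau$-periods of $y$, and all $|f_j|\le1$, then*
$$|\Lambda(f_1,\dots,f_k)|^{2^{r+s}}\ll\mathbb E_{h_1,\dots,h_r\sim\tilde\lambda}\,[f_i]_{R_1(h)\mu,\dots,R_s(h)\mu}+\tau.$$
*Here $R\mu$ is the law of $Ra$ for $a\sim\mu$.*

*Proof.* A *system* is a finite set $\mathcal Q\subset\mathbb Z[h_1,\dots,h_j,y]$ of polynomials vanishing at the origin. Each $Q\in\mathcal Q$ carries a function $f_Q$. Either $Q$ is *active* and $f_Q$ is one of $f_1,\dots,f_k$, or $Q$ is *inactive* and $f_Q=1$. (Inactive polynomials matter only in Section 7.) Put
$$I(\mathcal Q)=\mathbb E_{x,h,y}\prod_{Q\in\mathcal Q}f_Q(x+Q(h,y)).$$
Degrees and leading terms refer to the variable $y$. Two polynomials are in the same *class* if their difference does not involve $y$. By translating $x$, we may subtract one member of $\mathcal Q$ from all members. We start from $\{P_1,\dots,P_k\}$, whose classes are active singletons.

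*Eliminating an active class $\mathcal C$.* Translate so that $\mathcal C$ does not involve $y$. Write $I(\mathcal Q)=\mathbb E\,F_0(x,h)F_1(x,h,y)$, where $F_0$ is the product over $\mathcal C$. Let $a,a'$ be independent, both with law $\lambda$ or both with law $\mu$. Shifting $y$ by $a$ and applying Cauchy–Schwarz,
$$|I(\mathcal Q)|^2\ll\mathbb E_{x,h,y}|\mathbb E_aF_1(x,h,y+a)|^2+\tau=\mathbb E\,F_1(x,h,y)F_1(x,h,y+h_{j+1})+O(\tau),$$
where $h_{j+1}=a-a'$. The last average is $I(\mathcal Q')$, where $\mathcal Q'$ consists of $\mathcal C$, now inactive, together with $Q(y)$ and $Q(y+h_{j+1})$ for each $Q\notin\mathcal C$.

These polynomials are distinct. Setting $h_{j+1}=0$ shows that different classes never merge. A class of degree at least 2 becomes two classes of the same size. A class of degree 1 becomes one class of twice the size. In particular, every class stays wholly active or wholly inactive.

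*First phase, using $\lambda$.* We maintain an active *reference class* $\mathcal C$, translated so as not to involve $y$, and an active *target* $Q_1$. The target carries $f_i$, is alone in its class, and has the largest degree $e\ge1$ among the active polynomials. Initially the target is $P_i$, and the reference is a $P_{i'}$ with $i'\neq i$ maximising $\deg(P_i-P_{i'})$.

Suppose $e\ge2$. Choose an active $Q_*\notin\mathcal C$ of least degree, if possible with leading term different from that of $Q_1$. Eliminate $\mathcal C$. Take $Q_1(y+h_{j+1})$ as the new target and the class of $Q_*(y)$ as the new reference, and subtract $Q_*(y)$.

If the leading terms of $Q_*$ and $Q_1$ differ, the target still has degree $e$. Otherwise all active polynomials outside $\mathcal C$ had the same leading term, so all active polynomials now have degree at most $e-1$. The target then has degree exactly $e-1$, because its coefficient of $y^{e-1}$ involves $h_{j+1}$. Thus our conditions persist.

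Let $w_l$ count the different leading coefficients of active polynomials of degree $l$. The step preserves $w_l$ for $l>\deg Q_*$ and lowers it by one for $l=\deg Q_*$. So $(w_d,\dots,w_1)$ decreases lexicographically, and after some number $r$ of steps we have $e=1$.

*Second phase, using $\mu$.* The active classes now have degree at most 1 and distinct slopes. Let $R_1,\dots,R_s$ be the differences between the slope of the target and the other slopes. Eliminate the other $s$ active classes in turn. This creates no new active class. After a final translation, the target class is $\{\sum_j\omega_jR_jh_{r+j}:\omega\in\{0,1\}^s\}$, and the average is the one claimed. ∎

For $j\ge1$ put $\mathcal D_\mu f(x)=\mathbb E_{a_1,\dots,a_j\sim\tilde\mu}\prod_{\omega\ne0}f(x+\omega\cdot a)$, so that $[f]_{\mu^j}=\langle f,\mathcal D_\mu f\rangle$. The next lemma is a concatenation estimate in the spirit of [TZ2, PP, KKL].

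**Lemma 2.2.** *Suppose that $\lambda$ is supported on $\tau$-periods of $\mu$, and that every point in the support of $\sigma$ is the sum of a $\tau$-period of $\mu$ and a $\tau$-period of $\mu'$. If $|f|\le1$, then*
$$|\langle\mathcal D_\mu f,\mathcal D_{\mu'}f\rangle|\le[f]_{\lambda^{j-1},\sigma^j}^{1/2^{2j-1}}+O_j(\tau).$$

*Proof.* The inner product is $\mathbb E_{x,a,a'}\prod_{\omega\ne0}f(x+\omega\cdot a)f(x+\omega\cdot a')$. Take independent $u_2,\dots,u_j\sim\lambda$ and $w_1,\dots,w_j\sim\sigma$. Write $w_l=v_l+v_l'$ as in the hypothesis, with $v_l,v_l'$ determined by $w_l$. At a cost $O_j(\tau)$, substitute
$$x\to x+\sum u_l+\sum v_l',\qquad a_1\to a_1+\sum v_l,\qquad a_l\to a_l-u_l\ (l\ge2),\qquad a_l'\to a_l'-v_l'.$$
The factor $f(x+a_1)$ becomes $f(x+a_1+\sum u_l+\sum w_l)$. Every other factor $f(x+\omega\cdot a)$ has $\omega_l=1$ for some $l\ge2$, and so does not depend on $u_l$. Every factor $f(x+\omega\cdot a')$ has $\omega_l=1$ for some $l$, and so does not depend on $w_l$. Apply (2.1) in the variables $u_l,w_l$, and then Hölder's inequality. ∎

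## 3. Boxes of polynomials

In Sections 3 and 6 we take $\mathcal I=T\,\mathbb Z[T,Z_1,Z_2,\dots]$. Let $\mathcal V_t(D)$ be the integer span of the monomials
$$T^aZ_1^{\gamma_1}\cdots Z_t^{\gamma_t},\qquad1\le a\le D,\quad0\le\gamma_l\le D.$$
It has rank $D(D+1)^t$. Let $\mathcal B_t(D,L)\subset\mathcal V_t(D)$ be the box in which all these coefficients lie in $[L]$. The variables $Z_l$ are needed only for Theorem 2. For Theorem 1 the reader may take $t=0$ throughout.

Let $|p|_1$ be the sum of the absolute values of the coefficients of $p$. This norm is submultiplicative. Every $p\in\mathcal V_t(D)$ is a $(2|p|_1/L)$-period of the uniform measure on $\mathcal B_t(D,L)$.

**Proposition 3.1.** *There are integers $s\ge2$ and $E\ge B\ge1$, depending only on the $P_i$, such that for every integer $H\ge2$ there is a positive integer $q_0\le\exp(H^{O(1)})$ with the following property.*

*Let $m=D(D+1)^t$ and $L\ge\exp((mH)^C)$. Let $y$ be uniform on a translate of $\mathcal B_t(ED,L^E)$ in $\mathcal I$. Let $\sigma$ be the law of $p(q_0T^B,Z)$ for uniform $p\in\mathcal B_t(D,L)$. Then, for every $G$ and all $f_i:G\to[-1,1]$,*
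$$|\Lambda(f_1,\dots,f_k)|^C\ll\min_i\,[f_i]_{\sigma^s}+1/H.$$

It is essential that $s,B,E$ do not depend on $D$ or $H$.

*Proof.* Fix $i$, put $f=f_i$, and take $R_1,\dots,R_{s_0}$ from Lemma 2.1. Put $R=\prod_jR_j$ and $R_h=R(h_1T,\dots,h_rT)$.

*A Bézout identity.* Write $R_h=T^{B_0}K(h,T)$ with $K(h,0)\ne0$ as a polynomial in $h$. Let $h'$ be a second set of indeterminates. A common irreducible factor of $K(h,T)$ and $K(h',T)$ in $\mathbb Q[h,h',T]$ would lie in $\mathbb Q[T]$ and have a complex root $\zeta\ne0$. Then $R(\zeta h)$ would vanish identically, which is false. By Gauss's lemma the two polynomials are coprime in $\mathbb Q(h,h')[T]$. So for any $B>B_0$,
$$VR_h+V'R_{h'}=\rho(h,h')\,T^{B-1}\tag{3.1}$$
with $V,V'\in\mathbb Z[h,h',T]$ and $0\ne\rho\in\mathbb Z[h,h']$.

Choose one $B$ for all $i$. Let $q_0=(H^{C_0})!$, with $C_0$ so large that, for all $i$, every nonzero value of $\rho$ on $[-H,H]^{2r}$ divides $q_0$. Let $e$ bound the $T$-degrees of $R_h,V,V'$, and put $D_1=BD+e$.

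By the hypothesis on $L$, we have $mq_0^D\le L$, and all ranks below are at most $L$. The same bound holds for $q_0H^{O(1)}$. Put $\tau=2/L$.

*Differencing.* Apply Lemma 2.1 with $\lambda$ uniform on $T\cdot[H]$ and $\mu$ uniform on $\mathcal B_t(D_1+e,L^{3s_0+6})$. Both are supported on $\tau$-periods of $y$ if $E\ge\max(B+2e,3s_0+8)$. From now on the coordinates of $h$ are independent differences of two uniform elements of $[H]$.

Let $\mu_{h,j}$ be the law of $R_hp$ for uniform $p\in\mathcal B_t(D_1,L^{3j+3})$. Then $\mu_{h,j-1}$ is supported on $\tau$-periods of $\mu_{h,j}$. Also $\mu_{h,s_0}$ is supported on $\tau$-periods of each $R_l(hT)\mu$, because $p\prod_{l'\ne l}R_{l'}(hT)$ lies in $\mathcal V_t(D_1+e)$ and has norm at most $L^{3s_0+5}$. Put
$$X_j=\mathbb E_h[f]_{\mu_{h,j}^j,\,\sigma^{n_j}},\qquad n_j=\sum_{j<l\le s_0}l.$$
Lemma 2.1 and (2.4) give $|\Lambda|^C\ll X_{s_0}+1/H$.

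*Removing $h$.* Let $h'$ be an independent copy of $h$. By the Schwartz–Zippel lemma, $\rho(h,h')\ne0$ with probability $1-O(1/H)$. A point in the support of $\sigma$ has the form $q_0T^{B-1}p'$, with $p'\in\mathcal V_t(BD)$ and $|p'|_1\le L^2$. When $\rho(h,h')\ne0$, (3.1) writes this point as
$$R_h\cdot(q_0/\rho)Vp'+R_{h'}\cdot(q_0/\rho)V'p'.$$
The two cofactors lie in $\mathcal V_t(D_1)$ and have norm at most $L^3$. So for $j\ge1$ the summands are $\tau$-periods of $\mu_{h,j}$ and $\mu_{h',j}$ respectively.

For any $|g|\le1$, Cauchy–Schwarz and Lemma 2.2 now give
$$\big(\mathbb E_h[g]_{\mu_{h,j}^j}\big)^2\le\mathbb E_{h,h'}\langle\mathcal D_{\mu_{h,j}}g,\mathcal D_{\mu_{h',j}}g\rangle\le\mathbb E_h[g]_{\mu_{h,j-1}^{j-1},\,\sigma^j}^{1/2^{2j-1}}+O(1/H).$$
Take $g=\Delta_af$ and average over $a\sim\tilde\sigma^{n_j}$. By (2.2) and Hölder's inequality, $X_j^{4^j}\ll X_{j-1}+1/H$. Iterating gives $|\Lambda|^C\ll[f]_{\sigma^{n_0}}+1/H$. By (2.3), one value $s\ge2$ works for all $i$. ∎

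## 4. Simultaneous recurrence in large degree

We need Schmidt's theorem on small fractional parts with explicit dependence on the degree. Constants in this section are absolute, $e(x)=e^{2\pi ix}$, and $\|\cdot\|$ is the distance to $\mathbb Z$.

We use Vinogradov's lemma [GT3, Lemma 3.2] in the following form. Let $0<\sigma<1/2$, $\varepsilon\le\sigma/4$ and $Q\ge\sigma^{-O(1)}$. If $\|h\alpha\|\le\varepsilon$ for at least $\sigma Q$ values $h\in[Q]$, then $\|b\alpha\|\le\varepsilon\sigma^{-O(1)}/Q$ for some $1\le b\le\sigma^{-O(1)}$.

**Lemma 4.1.** *Let $C$ be a large integer, $j\ge1$, $0<\gamma\le1/2$, and $Q\ge K=\gamma^{-C^j}$. Let $p(q)=\alpha q^j+\cdots$ be a real polynomial of degree at most $j$. If $|\sum_{q\in I}e(p(q))|\ge\gamma Q$ for an interval $I\subseteq[Q]$, then $\|b\alpha\|\le KQ^{-j}$ for some $1\le b\le K$.*

*Proof.* For $j=1$, sum the geometric series. Let $j\ge2$. Squaring the sum shows that, for at least $\gamma^5Q$ values $h\in[Q]$, the sum of $e(p(q+h)-p(q))$ over some interval in $[Q]$ has modulus at least $\gamma^5Q$.

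Put $K'=\gamma^{-5C^{j-1}}$. By induction and the pigeonhole principle, some $b'\le K'$ satisfies $\|hjb'\alpha\|\le K'Q^{1-j}$ for at least $Q/K'^2$ values of $h$. Since $j\le K'$, Vinogradov's lemma gives $b\le K'^{O(1)}$ with $\|b\alpha\|\le K'^{O(1)}Q^{-j}$. This suffices if $C$ is large. ∎

**Lemma 4.2.** *Given real numbers $\alpha_{ij}$ $(i\le n,\ j\le J)$ and $0<\varepsilon\le1/2$, there is an integer $1\le q\le\varepsilon^{-(2n)^{CJ^2}}$ with $\|q^j\alpha_{ij}\|\le\varepsilon$ for all $i,j$.*

*Proof.* We first treat a single exponent $j$ by Schmidt's lattice method; compare [GT1, Appendix A]. Let $C_1$ be a large constant and put
$$\rho=C_1n,\qquad S=\lceil(\rho+n)/\varepsilon\rceil,\qquad A=(2nS+1)^n,\qquad K=(3A)^{C^j}.$$

*Claim.* Let $\mathcal L$ be a full lattice in a Euclidean space of dimension $r\le n$, whose dual $\mathcal L^*$ has at most $A$ points of norm at most $r$. For every vector $\alpha$ there is $1\le q\le(AK)^r$ with $\operatorname{dist}(q^j\alpha,\mathcal L)\le\rho+r$.

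We use induction on $r$, the case $r=0$ being trivial. Put $Q=(AK)^r$. We may assume that $\operatorname{dist}(q^j\alpha,\mathcal L)>\rho$ for all $q\in[Q]$.

Fix a nonzero smooth even real function $\chi$ supported in $[-1,1]$. In orthonormal coordinates, let $\psi$ have Fourier transform proportional to $\prod_l\chi(2\sqrt r\,\xi_l)$, with $\int\psi^2=1$. Then $\int|x|^2\psi^2=O(r^2)\le\rho^2/2$. The function $\phi(x)=(1-|x|^2/\rho^2)\psi(x)^2$ is nonpositive for $|x|>\rho$. Its Fourier transform is supported in the unit ball, with $\hat\phi(0)\ge1/2$ and $|\hat\phi|\le3/2$. By Poisson summation,
$$\sum_{\xi\in\mathcal L^*}\hat\phi(\xi)\,\mathbb E_{q\in[Q]}e(q^j\xi\cdot\alpha)\le0.$$
So some nonzero $\xi\in\mathcal L^*$ with $|\xi|\le1$ has $|\mathbb E_qe(q^j\xi\cdot\alpha)|\ge1/(3A)$.

Write $\xi=a\xi_0$ with $\xi_0$ primitive and $a\ge1$. Counting multiples of $\xi_0$ in the unit ball gives $|\xi_0|\ge1/A$, so $a\le A$. Lemma 4.1 gives $1\le b\le AK$ with $\|b\,\xi_0\cdot\alpha\|\le KQ^{-j}$. Since $\xi_0\cdot\mathcal L=\mathbb Z$, we can write
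$$b^j\alpha=v+\alpha'+\eta,\qquad v\in\mathcal L,\quad\alpha'\in\xi_0^\perp,\quad|\eta|\le(AK/Q)^j.$$

The dual of $\mathcal L\cap\xi_0^\perp$ is the orthogonal projection of $\mathcal L^*$ to $\xi_0^\perp$. Since $|\xi_0|\le1$, each of its points of norm at most $r-1$ lifts to a point of $\mathcal L^*$ of norm at most $r$. By induction there is $q'\le Q/(AK)$ with $\operatorname{dist}(q'^j\alpha',\mathcal L)\le\rho+r-1$. As $|q'^j\eta|\le1$, the choice $q=bq'$ proves the claim.

Apply the claim to $S\mathbb Z^n$ and $(S\alpha_{ij})_{i\le n}$. This handles one exponent $j$ with $q\le\varepsilon^{-(2n)^{O(j)}}$.

Finally, suppose that the exponents below $J$ can always be handled with $q\le\varepsilon^{-F}$. Choose $q_1$ to handle the exponent $J$ with precision $\varepsilon^{1+JF}$. Then choose $q_2\le\varepsilon^{-F}$ for the numbers $q_1^j\alpha_{ij}$ with $j<J$. The product $q_1q_2$ handles all exponents, with $F$ replaced by $F+(1+JF)(2n)^{O(J)}$. Induction on $J$ finishes the proof. ∎

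## 5. A dense model or a dense cell

We use the standard definitions of filtered nilmanifolds, Mal'cev bases and their metrics [GT3, LSS1]. Let $\mathsf G/\Gamma$ have filtration $\mathsf G=\mathsf G_0=\mathsf G_1\supseteq\mathsf G_2\supseteq\cdots$. We need the following facts from [GT3, Sections 2 and 6].

* The $i$-th block of Mal'cev coordinates gives a homomorphism $\pi_i:\mathsf G_i\to\mathbb R^{d_i}$ with kernel $\mathsf G_{i+1}$. It is invariant under conjugation by $\mathsf G$.
* It has a section $\psi_i(u)=\prod_l\exp(u_lX_l)$, the product running over that block of the basis. We have $\psi_i(\mathbb Z^{d_i})\subseteq\Gamma$, and left multiplication by $\psi_i(u)$ moves each point of $\mathsf G/\Gamma$ by at most $|u|_\infty$.
* Polynomial maps $\mathbb Z^m\to\mathsf G$ adapted to the filtration form a group, closed under affine substitutions. It contains the constants, and $\psi_i\circ p$ whenever $\deg p\le i$. If such a map $g$ takes values in $\mathsf G_i$, then $\pi_i\circ g$ has degree at most $i$.

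**Theorem 5.1** (Leng–Sah–Sawhney [LSS1, Theorem 1.2]). *Let $s\ge2$ and $0<\eta<1/2$. Suppose $f:[N]\to[-1,1]$ has $\|f\|_{U^s[N]}\ge\eta$. Put $\Omega=(\log(2/\eta))^{C_s}$. Then there are a nilmanifold $\mathsf G/\Gamma$ of degree $s-1$ and dimension at most $\Omega$, a polynomial map $g:\mathbb Z\to\mathsf G$, and a 1-Lipschitz function $\Phi:\mathsf G/\Gamma\to[-1,1]$, such that $\mathbb E_{n\in[N]}f(n)\Phi(g(n)\Gamma)\ge e^{-\Omega}$.*

Here we have taken a real or imaginary part and rescaled $\Phi$. We will not need the complexity bound that [LSS1] also supplies.

Let $s$ be as in Proposition 3.1, and fix weights $w_1,\dots,w_m\in[m]$. A *cell of side $\ell$* is a set
$$\{z+(q^{w_1}n_1,\dots,q^{w_m}n_m):\mathbf n\in[\ell]^m\},\qquad z\in\mathbb Z^m,\ q\ge1.$$
We identify it with $[\ell]^m$. Under this identification, a cell of a cell is a cell. The next lemma adapts [LSS2, Lemma 2.1], whose method is credited there to Green and Tao.

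**Lemma 5.2.** *Consider finitely many polynomial orbits $g(\mathbf n)\Gamma$, $\mathbf n\in\mathbb Z^m$, on nilmanifolds of degree at most $s$ and total dimension at most $\Omega\ge1$. Let $\ell\ge2m$ and $L\ge\ell^{(2m\Omega)^{Cm^2}}$. Then all but a proportion $O(1/\ell)$ of $[L]^m$ can be partitioned into cells of side $\ell$, on each of which every orbit has diameter $O(1/\ell)$.*

*Proof.* Say that an orbit has *type $(i,e)$* if it equals $g(\mathbf n)g_0\Gamma$, where $g_0\in\mathsf G$ is constant, $g$ is a polynomial map with values in $\mathsf G_i$, and $\deg(\pi_i\circ g)\le e$. All the given orbits have type $(1,1)$. Type $(i,0)$ implies type $(i+1,i+1)$, by moving a constant from $g$ into $g_0$. An orbit of type $(s,0)$ is constant.

Suppose that all the orbits have type $(i,e)$ on a box of side $L'$, where $1\le e\le i$. Let $\ell'\ge\ell$. The degree-$e$ parts of the maps $\pi_i\circ g$ have at most $\Omega m^s$ coefficients in total. Passing to a cell with parameter $q$ multiplies the coefficient of $\mathbf n^a$, $|a|=e$, by $q^{w\cdot a}$, whatever the base point $z$. Here $1\le w\cdot a\le sm$. Use Lemma 4.2 to choose $q$ so that all the new coefficients are within $\ell'^{-2s-1}$ of integers.

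Disjoint cells with this $q$ and side $\ell'$ fill all but a proportion $mq^m\ell'/L'$ of the box. This is at most $1/\ell'$ if $L'\ge\ell'^{F}$, for a suitable integer $F=(2m\Omega)^{O(m^2)}$.

On each cell, the degree-$e$ part of $\pi_i\circ g$ is $p+\varepsilon$. Here $p$ and $\varepsilon$ are homogeneous of degree $e$, the coefficients of $p$ are integers, and $|\varepsilon(\mathbf n)|_\infty\le1/\ell'$ on $[\ell']^m$. Set
$$g'=\psi_i(\varepsilon)^{-1}\,g\,g_0\,\psi_i(p)^{-1}g_0^{-1}.$$
This is a polynomial map into $\mathsf G_i$, and $\pi_i\circ g'=\pi_i\circ g-\varepsilon-p$ has degree at most $e-1$. Moreover $gg_0\Gamma=\psi_i(\varepsilon)g'g_0\Gamma$. So on each cell, every orbit is within $1/\ell'$ of one of type $(i,e-1)$.

Apply this step $s(s+1)/2$ times, with successive sides $\dots,\ell^{F^2},\ell^F,\ell$. ∎

For $F:[L]^m\to\mathbb R$, extended by zero to $\mathbb Z^m$, define
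$$\|F\|_*=\sup_{z\in\mathbb Z^m}\|F(z+\mathbf n_1+\dots+\mathbf n_s)\|_\square,\qquad\mathbf n_j\text{ uniform on }[L]^m.$$

**Proposition 5.3.** *Let $0<\varepsilon<1/2$, $0<\beta\le1$ and $\Theta\ge\exp((m+\log(1/\varepsilon))^C)$. Suppose $\ell\ge\Theta$ and $L\ge\ell^\Theta$. For each $f:[L]^m\to[0,1]$, at least one of the following holds:*

1. *$f$ has average greater than $\beta$ on a cell of side $\ell$ inside $[L]^m$;*
2. *there is $g:[L]^m\to[0,\beta]$ with $\|f-g\|_*\le\varepsilon$.*

*Proof.* We first transfer Theorem 5.1 to boxes. Let $|F|\le1$ and $\|F\|_*>\varepsilon$. Fixing one copy of each variable in the box norm gives
$$|\mathbb E\,F(z+\mathbf n_1+\dots+\mathbf n_s)\,b_1\cdots b_s|\ge\varepsilon^{2^s}$$
for some $z$ and some $b_j$ as in (2.1). Since this average is nonzero, every point $z+\sum\mathbf n_j$ differs from every point of $[L]^m$ by less than $L_1=(s+1)L$ in each coordinate.

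Put $\iota(\mathbf n)=\sum_ln_lL_1^{l-1}$ and $N_0=L_1^m$. Define $\tilde F$ on $\mathbb Z/2^sN_0\mathbb Z$ by $\tilde F\circ\iota=F$ on $[L]^m$, and $\tilde F=0$ elsewhere. The previous remark shows that $F(z+\sum\mathbf n_j)=\tilde F(\iota z+\sum\iota\mathbf n_j)$.

Apply (2.1) on this cyclic group, absorbing the indicators of $\iota([L]^m)$ into the $b_j$; this is possible because $s\ge2$. We obtain $\|\tilde F\|_{U^s[N_0]}\ge\varepsilon^{2^s}C^{-m}$. By Theorem 5.1, $\langle F,\phi\rangle\ge\kappa$ for some $\phi\in\mathcal F$. Here
$$\kappa=e^{-\Omega},\qquad\Omega=(m+\log(1/\varepsilon))^{O(1)},$$
and $\mathcal F$ consists of the functions on $[L]^m$ obtained by evaluating a 1-bounded, 1-Lipschitz function along a polynomial orbit of degree $s-1$ and dimension at most $\Omega$.

Now suppose that (2) fails. By the minimax theorem, some $\psi$ in the closed convex hull of $\mathcal F$ has $\langle f-g,\psi\rangle\ge\kappa$ for all $g:[L]^m\to[0,\beta]$. Taking $g=\beta1_{\psi>0}$ and using $f\ge0$ gives $\langle f-\beta,\psi_+\rangle\ge\kappa$, where $\psi_+=\max(\psi,0)$.

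Random sampling gives an average $\psi'$ of $O(\kappa^{-2})$ members of $\mathcal F$ with $\|\psi-\psi'\|_2\le\kappa/2$. Hence $\langle f-\beta,\psi'_+\rangle\ge\kappa/2$.

Apply Lemma 5.2 to these orbits. Their total dimension is $O(\Omega\kappa^{-2})$, so the hypothesis on $L$ suffices. On each cell, $\psi'_+$ is within $O(1/\ell)$ of a nonnegative constant. If (1) also failed, we would get $\langle f-\beta,\psi'_+\rangle\le O(1/\ell)<\kappa/2$, a contradiction. ∎

## 6. The density increment

Put $t^-=\max(t-1,0)$ and $Z_0=1$. Let $s,B,E$ be as in Proposition 3.1.

**Proposition 6.1.** *Let $0<\delta\le1/2$, $m=D(D+1)^{t^-}$ and $\Theta\ge\exp((m/\delta)^C)$. Let $\ell\ge\Theta$ and $M\ge\ell^\Theta$. If $A\subseteq\mathcal B=\mathcal B_t(dED,M)$ has density $\alpha\ge\delta$, then one of the following holds.*

*(a) $A$ contains $x+P_1(y),\dots,x+P_k(y)$, where $y=TZ_t+y_1$ and $y_1\in\mathcal V_{t^-}(ED)$ has nonnegative coefficients.*

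*(b) For some $x\in\mathcal I$ and $q\ge1$, the set $\{p\in\mathcal B_{t^-}(D,\ell):x+p(qT^B,Z)\in A\}$ has density at least $(1+\frac1{4k})\alpha$.*

*Proof.* Choose constants $C_1,C_2,C$ in this order, each sufficiently large. Put
$$H=\lceil\delta^{-C_1}\rceil,\qquad L=\ell^{\lceil\exp((m/\delta)^{C_2})\rceil},\qquad\beta=\min\big(1,(1+\tfrac1{4k})\alpha\big).$$
Take $q_0$ from Proposition 3.1. Let $G=\mathcal V_t(dED)/M\mathcal V_t(dED)$. It is a quotient of $\mathcal I$, by discarding the other monomials, and $\mathcal B$ is a set of representatives. Let $y$ be uniform on $TZ_t+\mathcal B_{t^-}(ED,L^E)$.

A *tile* is a translate of $\{p(q_0T^B,Z):p\in\mathcal B_{t^-}(D,L)\}$. It is a product of arithmetic progressions in $m$ of the coordinate directions of $\mathcal B$. So disjoint tiles inside $\mathcal B$ cover all but a proportion $mq_0^DL/M\le1/H$ of it. Let $f$ be the indicator of the part of $A$ they cover.

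Identify each tile with $[L]^m$, and give the coordinate of a monomial $T^aZ^\gamma$ the weight $a$. A cell of side $\ell$ in a tile is then exactly a set
$$\{x+p(qq_0T^B,Z):p\in\mathcal B_{t^-}(D,\ell)\}.$$
Apply Proposition 5.3 on each tile with $\varepsilon=(s+2)^{-m}/H$. If its first alternative ever holds, then $\beta<1$ and we obtain (b).

Otherwise, combine the resulting functions into $g:G\to[0,\beta]$, equal to zero off the tiles. Extend $f-g$ periodically to $\mathcal V_t(dED)$. For fixed $x$, the points $x+a_1+\dots+a_s$ with $a_j\in\operatorname{supp}\sigma$ form an $m$-dimensional cube of side at most $sL$. By a volume count, this cube meets at most $(s+2)^m$ of the tiles and their periodic copies. The triangle inequality therefore gives $[f-g]_{\sigma^s}\le1/H$.

By Proposition 3.1, $\Lambda$ is $O(H^{-c})$ whenever one entry is $f-g$ and the others are bounded by 1. Hence
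$$\mathbb Eg\ge\alpha-O(H^{-c})\ge(1-\tfrac1{2k})\beta,\qquad\Lambda(f)=\Lambda(g)+O(H^{-c}).$$
The inequality $\prod u_i\ge1-\sum(1-u_i)$ for $u_i\in[0,1]$, applied to $g/\beta$, gives $\Lambda(g)\ge\beta^k/2$. Thus $\Lambda(f)\ge\delta^k/4$.

Finally, since $P_i(0)=0$, each $P_i(y)$ lies in $\mathcal V_t(dED)$, and $|P_i(y)|_1\le L^{O(1)}$. For uniform $x\in\mathcal B$, the probability that some $x+P_i(y)$ leaves $\mathcal B$ is at most $L^{O(1)}/M<\delta^k/4$. So some configuration counted by $\Lambda(f)$ does not wrap around, and (a) holds. ∎

**Theorem 6.2.** *Let $0<\delta\le1/2$, let $n$ be least with $(1+\frac1{4k})^n\delta>1$, and let $t\in\{0,n\}$. There is a box $\mathcal B=\mathcal B_t(D,M)$ with $M\ge2$ and*
$$\log\log|\mathcal B|\le\begin{cases}\delta^{-C}&(t=0),\\ \exp(C\log^2(1/\delta))&(t=n),\end{cases}$$
*in which every subset of density at least $\delta$ contains $x+P_1(y),\dots,x+P_k(y)$ for some*
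$$y=qT^aZ_j+y_1,\qquad q,a\ge1.\tag{6.1}$$
*Here $y_1\in T\mathbb Z[T,Z_1,\dots,Z_{j-1}]$ has nonnegative coefficients, $j=0$ if $t=0$, and $1\le j\le n$ if $t=n$.*

*Proof.* Put $D=(dE)^n=\delta^{-O(1)}$, $\Theta=\lceil\exp(((D+1)^{t+1}/\delta)^C)\rceil$ and $M=\Theta^{\Theta^n}$. The size bounds follow because $n\ll\log(1/\delta)$.

Apply Proposition 6.1 repeatedly. Each time (b) occurs, replace the set by the new set in (b), and replace $(t,D,M)$ by $(t^-,D/(dE),M^{1/\Theta})$. Since density is at most 1, case (a) occurs within $n$ applications.

The maps $p\mapsto x+p(qT^B,Z)$ used up to that point compose to a map $p\mapsto x'+p(q'T^a,Z)$. Substitution is a ring endomorphism, so this map sends the configuration in (a) to a configuration of the stated form in the original set. ∎

**Proof of Theorem 1.** Choose an integer $y_*\ge1$ such that the $P_i(y)$ are distinct for all $y\ge y_*$. Let $|A|=2\delta N$, and take $\mathcal B$ from Theorem 6.2 with $t=0$. Evaluation at $T=y_*$ maps $\mathcal B$ into $[DMy_*^D]$. If $\log\log N\ge\delta^{-C}$ with $C$ large, then $DMy_*^D\le\delta N$.

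Averaging over $x\in[N]$ gives an $x$ for which $\{p\in\mathcal B:x+p(y_*)\in A\}$ has density at least $\delta$. Apply Theorem 6.2 and evaluate at $y_*$. By (6.1) we have $y(y_*)\ge y_*$, so we obtain a progression in $A$. ∎

## 7. The primes

We transfer the case $t=n$ of Theorem 6.2. Its advantage is that $y$ is linear in $Z_j$, so the order of pseudorandomness needed does not depend on $\delta$. As in [HR, H], we use a large modulus $W$.

Let $N$ be large, and set
$$\theta=(\log\log N)^{-1/2},\qquad H=\lfloor N^\theta\rfloor,\qquad w=\tfrac\theta2\log N,\qquad W=\prod_{p\le w}p\le H,$$
$$V=H^{\theta^{-1/8}},\qquad L=\lceil H^{\theta^{-1/4}}\rceil,\qquad X=H^{\theta^{-1/2}}=N^{o(1)}.$$
Take $\mathcal I=W\mathbb Z$ and $G=W\mathbb Z/WN'\mathbb Z$, where $N'=\lceil2N/W\rceil$. Represent $G$ by $W\cdot[N']$. Fix $b\in[W]$ coprime to $W$, and a sufficiently large constant $K_0$.

**Lemma 7.1.** *There is $\nu:G\to[1/2,H^{o(1)}]$ such that $\nu(x)\gg\frac{\phi(W)}W\log N$ whenever $x+b$ is a prime above $\sqrt N$, and*
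$$\mathbb E_x\prod_{l\le K}\nu(x+a_l)=1+O(\theta)$$
*for all $K\le K_0$ and all distinct $a_l\in W\mathbb Z\cap[-\sqrt N,\sqrt N]$.*

*Proof.* We follow [GT2, Appendix D] and [H, Section 5]. Fix a smooth real $\chi$ supported in $[-1,1]$ with $\chi(0)=1$. Put $S=N^{1/(10K_0)}$ and $c_\chi=\int_0^\infty\chi'^2$. With $\mu$ the Möbius function, let $\nu=(1+\nu_0)/2$, where
$$\nu_0(x)=\frac{\phi(W)\log S}{c_\chi W}\Big(\sum_{e\mid x+b}\mu(e)\chi\Big(\frac{\log e}{\log S}\Big)\Big)^2.$$
The lower bound at primes is clear. The divisor bound gives $\nu\le N^{O(\theta^2)}=H^{o(1)}$.

It suffices to prove the correlation estimate for $\nu_0$. Wraparound affects a proportion $N^{-1/2+o(1)}$ of the $x$ and is negligible. Write $\chi(u)=\int\varphi(\xi)e^{-(1+i\xi)u}\,d\xi$ with $\varphi$ Schwartz, and expand the divisor sums. Up to an error $N^{-c}$, the correlation equals
$$\Big(\frac{\phi(W)\log S}{c_\chi W}\Big)^K\int\prod_{p>w}\mathcal E_p\prod_l\varphi(\xi_l)\varphi(\xi_l')\,d\xi_l\,d\xi_l'.$$
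Here $z_l=(1+i\xi_l)/\log S$, $z_l'=(1+i\xi_l')/\log S$, $\Delta=\prod_{l<l'}(a_l-a_{l'})$, and
$$\mathcal E_p=1-\frac1p\sum_l\big(p^{-z_l}+p^{-z_l'}-p^{-z_l-z_l'}\big)+O\Big(\frac{1_{p\mid\Delta}}p\Big).$$
Indeed, for $p>w$ the events $p\mid x+a_l+b$ each have density $1/p$, and they are disjoint unless $p\mid\Delta$. Since $0<|\Delta|\le N^{O(1)}$,
$$\sum_{p>w,\ p\mid\Delta}\frac1p\le\sum_{w<p\le\log N}\frac1p+O\Big(\frac1{\log\log N}\Big)\ll\theta.$$
When all $|\xi_l|,|\xi_l'|\le\sqrt{\log N}$, comparison with the Euler product of $\zeta$ therefore gives
$$\prod_{p>w}\mathcal E_p=(1+O(\theta))\prod_l\frac W{\phi(W)}\cdot\frac{z_lz_l'}{z_l+z_l'}.$$
The remaining range is negligible, since the Euler product is always $(\log N)^{O(1)}$ and $\varphi$ decays rapidly. We finish with the identity [GT2, Lemma D.2]
$$\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\varphi(\xi)\varphi(\xi')\,d\xi\,d\xi'=c_\chi.\qquad∎$$

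By the Schwartz–Zippel lemma and the bound $\nu\le H^{o(1)}$, we obtain the following.

**(PR)** Let $Q_1,\dots,Q_K$, $K\le K_0$, be distinct polynomials of bounded degree in boundedly many independent random integers, each with point masses at most $1/H$. If their values lie in $W\mathbb Z\cap[-\sqrt N,\sqrt N]$, then $\mathbb E\prod_l\nu(x+Q_l)=1+O(\theta)$.

**Lemma 7.2.** *Let $u\ne0,y_0,e_1,\dots,e_k$ lie in $W\mathbb Z\cap[-X,X]$, and let $H\le L'\le X$. Let $y$, $\lambda$, $\mu$ be uniform on $y_0+u[HL']$, $u[H]$, $u[L']$ respectively. Then Lemma 2.1 holds for functions with $|f_j|\le2\nu(\cdot+e_j)$, with $\theta^{1/2}$ in place of $\tau$. The same is true for any other fixed family of distinct polynomials with zero constant term, if $K_0$ is large in terms of that family.*

*Proof.* As in [TZ1], we repeat the differencing with weights. When a polynomial becomes inactive in the proof of Lemma 2.1, let it carry the translate of $\nu$ that bounds its function. The polynomials in a system are distinct and vanish at the origin, so they remain distinct after adding the constants $e_j$. Their values are $X^{O(1)}$, so (PR) applies.

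In an elimination step, $|F_0|\ll F_0^*$, where $F_0^*$ is the corresponding product of translates of $\nu$. By (PR), $\mathbb EF_0^*\ll1$. Apply Cauchy–Schwarz with the weight $F_0^*$. The shifts of $y$ cost $H^{-1+o(1)}$, so $|I(\mathcal Q)|^2\ll|I(\mathcal Q')|+\theta$.

The final average is $\mathbb E_{x,h}F_0(x,h)\mathcal W(x,h)$. Here $F_0$ is the desired cube product of $f_i$, and $\mathcal W$ is the average over $y$ of the inactive factors. Every inactive polynomial involves $y$, since it is not in the target class. Expanding with two independent copies of $y$, (PR) gives $\mathbb EF_0^*(\mathcal W-1)^2\ll\theta$. By Cauchy–Schwarz, replacing $\mathcal W$ by 1 costs $O(\theta^{1/2})$. ∎

Now let $s$ be the largest of the values given by Lemma 2.1 for $P_1,\dots,P_k$. Call $\mathbf v\in(W\mathbb Z)^s$ *admissible* if $0<|v_j|\le V$ for all $j$. Write $[F]_{\mathbf v}=[F]_{\mu_1,\dots,\mu_s}$, where $\mu_j$ is uniform on $v_j[L]$.

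**Lemma 7.3.** *If $0\le f\le\nu$, there is $g:G\to[0,1]$ such that $|\mathbb E(f-g)|+[f-g]_{\mathbf v}\ll(\log(1/\theta))^{-c}$ for all admissible $\mathbf v$.*

*Proof.* We combine the dense model argument of [G2, RTTV] with the densification of [CFZ]. A *dual function* is a function
$$\mathcal D(x)=\mathbb E_{a_j\sim\tilde\mu_j}\prod_{\omega\ne0}F_\omega(x+\omega\cdot a)$$
for an admissible $\mathbf v$. Let $\mathcal F$ be the set of those with all $|F_\omega|\le1$. Then $1\in\mathcal F$ and $\mathcal F=-\mathcal F$.

*Step 1: products.* Take $\mathcal D_1,\dots,\mathcal D_J\in\mathcal F$ with $1\le J\le\log(1/\theta)$, and let $v$ be the product of all their $sJ$ directions. Let $u_1,\dots,u_s$ be independent and uniform on $v[H]$. In $\langle\nu-1,\prod_l\mathcal D_l\rangle$, shift $x$ by $\sum u_j$, and shift the variable $a_j$ of every $\mathcal D_l$ by $-u_j$. This costs $O(JV^{sJ}H/L)=O(\theta)$.

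Each factor with $\omega_j=1$ is now independent of $u_j$. By (2.1), Hölder's inequality and (PR),
$$|\langle\nu-1,\mathcal D_1\cdots\mathcal D_J\rangle|\ll\theta^{1/2^s}.$$

*Step 2: the model.* Put $\varepsilon=(\log(1/\theta))^{-1/3}$. We claim that some $g:G\to[0,1]$ has $|\langle f-g,\mathcal D\rangle|\le\varepsilon$ for all $\mathcal D\in\mathcal F$.

If not, the minimax theorem gives $\psi$ in the closed convex hull of $\mathcal F$ with $\langle f-g,\psi\rangle\ge\varepsilon$ for all such $g$. Taking $g=1_{\psi>0}$ gives $\langle\nu-1,\psi_+\rangle\ge\varepsilon$. On $[-1,1]$, the function $u_+$ is within $\varepsilon/10$ of a Bernstein polynomial of degree $O(\varepsilon^{-2})$ with coefficients $\exp(O(\varepsilon^{-2}))$. Step 1 then gives
$$\varepsilon\le\varepsilon/2+\exp(O(\varepsilon^{-2}))\,\theta^{1/2^s},$$
which is false for large $N$.

*Step 3: unbounded entries.* Let $\mathcal D$ be a dual function with all $|F_\omega|\le\nu$ or $|F_\omega|\le1$. Let $\mathcal D^\flat$ be its truncation to $[-1,1]$. We claim that
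$$\langle\nu,\mathcal D^2\rangle=\langle\mathcal D^\flat,\mathcal D\rangle+O(\theta^c).\tag{7.1}$$

Expand $\langle\nu-1,\mathcal D^2\rangle$ with variables $a,a'$. Let $y$ be uniform on $v_1\cdots v_s[H^2]$. At a cost $O(\theta)$, shift $a_j$ by $2^{j-1}y$ and $a_j'$ by $2^{s+j-1}y$. For fixed $a,a'$, we obtain an average over a fixed family of distinct linear polynomials in $y$. Apply Lemma 7.2 with target $\nu-1$. Here $r=0$, and the resulting box expression is $O(\theta)$ by (PR). Hence $\langle\nu-1,\mathcal D^2\rangle=O(\theta^c)$.

Let $\mathcal D^*$ be the dual function with each $F_\omega$ replaced by its bound, $\nu$ or 1. Then $|\mathcal D|\le\mathcal D^*$ and $|\mathcal D-\mathcal D^\flat|\le|\mathcal D^*-1|$. By (PR), $\|\mathcal D^*-1\|_2^2\ll\theta$. This proves (7.1).

*Step 4: densification.* Fix $\mathbf v$. Consider cube averages $\mathbb E\prod_\omega F_\omega(x+\omega\cdot a)$ with $F_0=(f-g)/2$, in which each other entry is bounded by $\nu$ or by 1. Let $\varepsilon_j$ be their largest absolute value when at most $j$ of the other entries are not bounded by 1. Step 2 gives $\varepsilon_0\le\varepsilon$.

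Take such an average with an unbounded entry $F_\omega$, $\omega\ne0$. By the symmetry of the cube, it equals $\langle F_\omega,\mathcal D\rangle$ for a dual function $\mathcal D$ of the remaining entries. Its square is $O(\langle\nu,\mathcal D^2\rangle)$. The quantity $\langle\mathcal D^\flat,\mathcal D\rangle$ is the same cube average with $F_\omega$ replaced by a 1-bounded function. So (7.1) gives $\varepsilon_j^2\ll\varepsilon_{j-1}+\theta^c$. After $2^s-1$ steps we obtain $[f-g]_{\mathbf v}\ll\varepsilon^c$. ∎

**Proof of Theorem 2.** Let $A$ be the set of primes, and put $\delta_0=\exp(-c_0\sqrt{\log_6N})$ with $c_0$ small. Discard the primes up to $\sqrt N$, and choose the most popular residue class $b$ modulo $W$. For a small constant $c_1$, the function
$$f(x)=c_1\tfrac{\phi(W)}W(\log N)\,1_A(x+b)$$
satisfies $0\le f\le\nu$ and $\mathbb Ef\ge4\delta$, for some $\delta\asymp\delta_0$.

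Take $\mathcal B$ from Theorem 6.2 with $t=n$. Then $\log\log|\mathcal B|\le\sqrt{\log_5N}$, so
$$|\mathcal B|/\delta=(\log(1/\theta))^{o(1)}.\tag{7.2}$$
Take $g$ from Lemma 7.3. Then $\mathbb Eg\ge3\delta$, so $\{g\ge\delta\}$ has density at least $2\delta$.

Fix $z\in[HL]^n$. For at least a proportion $\delta$ of the $x\in G$, the set $\{p\in\mathcal B:g(x+p(W,z))\ge\delta\}$ has density at least $\delta$. It therefore contains a configuration as in Theorem 6.2. There are at most $d|\mathcal B|^2$ such configurations in $\mathcal B$, because $(P_1-P_2)(y)$ determines $y$ up to $d$ choices. So some $y$ of the form (6.1) satisfies
$$\mathbb E_z\,\mathbb E_x\prod_ig\big(x+P_i(y(W,z))\big)\ge\kappa:=\frac{\delta^{k+1}}{d|\mathcal B|^2}.$$

Fix all coordinates of $z$ other than $z_j$ so that this inequality persists. Then $y(W,z)$ is uniform on $y_0+u[HL]$, where $u=qW^a$ and $y_0\ge0$ are multiples of $W$. Let $\Lambda$ be the corresponding average, so that $\Lambda(g)\ge\kappa$.

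The polynomial $y$ has nonnegative coefficients, and $(P_1-P_2)(y)\in\mathcal B-\mathcal B$. Hence its total degree and its coefficient sum are $O(|\mathcal B|)$. By (7.2), $u\le H^{\log(1/\theta)}$ and $y_0\le X$.

Apply Lemma 7.2 with $L'=L$. The directions $uR_l(h)$ have size $(uH)^{O(1)}\le V$. They are all nonzero outside an event of probability $O(1/H)$, which contributes $H^{-1+o(1)}$. Telescoping, (2.3) and Lemma 7.3 give
$$\Lambda(f)\ge\kappa-O\big((\log(1/\theta))^{-c}\big)>0,$$
where the last inequality follows from (7.2).

So the support of $f$ contains $x+P_1(y),\dots,x+P_k(y)$ modulo $WN'$, for an integer $y$ with $W\le y\le N^{o(1)}$. The support lies in $[N]$ and $WN'\ge2N$, so this configuration lifts to $\mathbb Z$. Its terms are distinct because $y\ge W\ge y_*$. Adding $b$ gives a progression in $A$. ∎
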